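\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assu}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\begin{center}
{\Large\bf An Arrhenius law in the passage from kinetic Ising models to continuum interface theory}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

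\begin{abstract}
We determine the exponential rate at which the zero field Ising model in dimension $d\ge3$ relaxes to equilibrium at any fixed subcritical temperature. We treat Glauber and Kawasaki dynamics, on a torus or in a Lipschitz domain of size $L$ with free boundary conditions. The relaxation time is shown to be $\exp((\Delta+o(1))L^{d-1})$, where $\Delta$ is the largest barrier in the landscape of the macroscopic surface energy. An analogous formula holds for every fixed eigenvalue of the generator. For Glauber dynamics $\Delta$ is the min-max width of the domain with respect to the surface tension. We compute $\Delta$ for both dynamics in long bars at all subcritical temperatures, and for Glauber dynamics in cubes and tori at low temperature.
\end{abstract}

\tableofcontents

\section{Introduction}

Below its critical temperature a ferromagnet reaches equilibrium extremely slowly. In order to reverse its magnetization, a sample has to create a domain wall and move it from one side to the other. The Arrhenius picture predicts that the logarithm of the waiting time is the cost of the most expensive wall on the cheapest route. For a fixed state space and vanishing temperature this is a classical theorem, see e.g.\ \cite{HS}. At fixed temperature and diverging volume the cost is a free energy. The prediction then includes the assertion that the microscopic degrees of freedom create no further bottleneck, and this is hard to justify.

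For the Ising model the equilibrium side of the problem is well understood. In dimension $d\ge3$ the work of Bodineau \cite{Bo99} and of Cerf and Pisztora \cite{CP00,CP01} shows that the probability of a macroscopic phase region is governed by an anisotropic perimeter, see also \cite{BIV}. By \cite{Bo05,Bo06} this holds up to the critical temperature.

On the dynamical side, the sharp rate has been found for Glauber dynamics in the plane. Martinelli \cite{Ma} proved at low temperature that the relaxation time in a square of side $L$ with free boundary is $\exp((\tau(\e_1)+o(1))L)$, where $\tau$ is the surface tension. Cesi, Guadagni, Martinelli and Schonmann \cite{CGMS} extended this to all subcritical temperatures. For $d\ge3$ the logarithm of the relaxation time is known to be of order $L^{d-1}$: the lower bound is due to Thomas \cite{Th} at low temperature and follows from \cite{Pi,Bo05} in general, and the upper bound comes from canonical paths, see \cite{Sc}. The two constants do not match. For the conservative Kawasaki dynamics, Cancrini, Cesi and Martinelli \cite{CCM} proved an upper bound of surface order in all dimensions and a lower bound of that order in the plane, again with different constants.

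Related results concern metastability in a weak field, see \cite{SS,GMV} for $d=2$ and \cite{BGW} for an upper bound in higher dimensions. Wouts \cite{Wo} used barriers of the surface energy to obtain lower bounds for the dilute model. To our knowledge, in the zero field problem with $d\ge3$ even the existence of an exponential rate has remained open for both dynamics.

The aim of this paper is to prove that the rate exists and to identify it, for all $d\ge3$ and all subcritical temperatures. Three difficulties are absent from the planar Glauber problem. First, the equilibrium theory locates interfaces only in $L^1$ and gives no control on thin filaments. Second, the surface tension is not explicit, so the optimal route is not known in advance. Third, Kawasaki dynamics is not monotone.

Our main result states that every low lying eigenvalue of the generator is determined, on the exponential scale, by the connectivity of the sublevel sets of the surface energy. The only difference between the two dynamics is a volume constraint. The flip or exchange rates need only be reversible and bounded from above and below.

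The proof shares its use of an intermediate scale with the mesoscopic localization by which Friedrich and Schmidt \cite{FS} carried a cleavage law for brittle crystals from the plane to higher dimensions. They separate bulk and surface effects in an auxiliary problem on a cell of intermediate size, with data given by averages. They then cut the body along planes which meet few broken lattice cells. We work with two independent copies of the Ising model, the role of broken cells being played by long clusters of disagreement. Our cell problem bounds the volume of these clusters by an affine function of the averaged magnetizations. If the copies have the same macroscopic profile, we can therefore find a fine grid which meets few of them. Along this grid the copies can be exchanged piece by piece at negligible cost. Hence there is no bottleneck among configurations with a given profile.

Several further tools are borrowed. The two-replica bonds are of the type introduced in \cite{CMR}, and cluster swapping was developed in \cite{Sh}; see \cite{EHL} for a recent application. Encoding a path by a complementary configuration goes back to \cite{JS}. The conservation law is handled by the mountain climbing lemma \cite{GPY}.

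We do not obtain subexponential prefactors. Moreover, the variational formula holds at all subcritical temperatures, but for cubes and tori we evaluate it only for Glauber dynamics at low temperature. Closer to the critical point this seems to require more information on the anisotropy of $\tau$.

The paper is organized as follows. Section 2 contains the model and the main theorem. In Section 3 we quote the equilibrium results that we need and introduce interpolations and two-replica bonds. Section 4 treats the cell problem and the resulting exchange estimate. The main theorem is proved in Section 5. In Section 6 we compute the barrier in examples.

\section{The model and main results}

\subsection{The discrete model}

Throughout, $d\ge3$ and the inverse temperature $\beta>\beta_c(d)$ are fixed. Let $\Omega$ be either a bounded connected open subset of $\R^d$ with Lipschitz boundary or the torus $(\R/\Z)^d$. For $L\in\mathbb N$ let
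$$\Lambda=\{x\in\Z^d:\dist_\infty(x,L\Omega)<1\},\qquad\text{respectively}\qquad \Lambda=(\Z/L\Z)^d .$$
With nearest neighbor edges this is a connected graph. The Ising measure on $\{-1,1\}^\Lambda$ is
$$\mu(\sigma)=Z^{-1}\exp\Big(\beta\sum_{xy}\sigma_x\sigma_y\Big),$$
where the sum runs over the edges of $\Lambda$. We write $\mu^\pm$ for the plus and minus states on $\Z^d$ and $m_*=\mu^+(\sigma_0)>0$. We consider two continuous time Markov chains.

\begin{itemize}
\item For \emph{Glauber dynamics} the state space is $S=\{-1,1\}^\Lambda$, and a move flips one spin.
\item For \emph{Kawasaki dynamics} we fix $v\in(0,|\Omega|)$ and integers $M_L\equiv\#\Lambda \pmod 2$ with $L^{-d}M_L\to m_*(2v-|\Omega|)$. The state space is $S=\{\sigma:\sum_x\sigma_x=M_L\}$, and a move exchanges two opposite neighboring spins.
\end{itemize}
In both cases $\pi$ denotes the restriction of $\mu$ to $S$. We do not normalize it.

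\begin{assu}\label{assu}
There is $c_0>0$, independent of $L$, such that the rate of every move $\sigma\to\zeta$ satisfies $c_0\le c(\sigma,\zeta)\le c_0^{-1}$ and $\pi(\sigma)c(\sigma,\zeta)=\pi(\zeta)c(\zeta,\sigma)$.
\end{assu}

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of minus the generator. The relaxation time is $1/\lambda_1$.

\subsection{Surface energy and scaling}

Interfaces have a cost of order
$$N:=L^{d-1}.$$
Let $\tau$ be the surface tension, normalized so that a flat interface with normal $\nu$ and area $A$ has weight $e^{-(\tau(\nu)+o(1))A}$. Its homogeneous extension is a norm with the symmetries of the lattice \cite{LP,MMR}. Consequently, with $\tau_1=\tau(\e_1)$,
\begin{equation}\label{eq:tau}
\tau_1|\nu|_\infty\le\tau(\nu)\le\tau_1|\nu|_1,\qquad \max_{S^{d-1}}\tau\le d\min_{S^{d-1}}\tau .
\end{equation}
For a set $E\subset\Omega$ of finite perimeter (see \cite{AFP}), thought of as the region of the plus phase, put
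$$\cP(E)=\int_{\Omega\cap\partial^*E}\tau(\nu_E)\,d\mathcal H^{d-1}.$$
The class $\cA$ of \emph{admissible} sets consists of all sets of finite perimeter for Glauber dynamics, and of those with $|E|=v$ for Kawasaki dynamics. The sublevel sets $\cA_h=\{E\in\cA:\cP(E)\le h\}$ are compact for the metric $|E\triangle F|$. We define
$$H(E,F)=\inf\{h: E\text{ and }F\text{ lie in the same connected component of }\cA_h\}$$
and, for $k\ge1$,
\begin{equation}\label{eq:Delta}
\Delta_k=\sup_{E_0,\dots,E_k\in\cA}\ \min_{i\ne j}\Big(H(E_i,E_j)-\max\{\cP(E_i),\cP(E_j)\}\Big).
\end{equation}
Thus $\Delta_k$ is the largest depth which $k+1$ mutually separated wells of $\cP$ can have.

\subsection{Arrhenius law}

\begin{theorem}\label{th:main}
Let $d\ge3$, $\beta>\beta_c$, and let Assumption \ref{assu} hold. For both dynamics and every $k\ge1$ the number $\Delta_k$ is finite and
$$\lim_{L\to\infty}\frac1{L^{d-1}}\log\frac1{\lambda_k}=\Delta_k .$$
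\end{theorem}

The total variation mixing time lies between $c/\lambda_1$ and $CL^d/\lambda_1$. Hence it is also equal to $\exp((\Delta_1+o(1))L^{d-1})$. Without the volume constraint, $\Delta_1$ is a min-max width.

\begin{corollary}\label{cor:width}
For Glauber dynamics
$$\lim_{L\to\infty}\frac1{L^{d-1}}\log\frac1{\lambda_1}=W(\Omega):=\inf_{(E_t)}\ \sup_{0\le t\le1}\cP(E_t),$$
where the infimum is over all $L^1$-continuous paths with $E_0=\emptyset$ and $E_1=\Omega$.
\end{corollary}

In Section \ref{sec:ex} we show that for a long bar with axis $a$ and cross section $\Sigma$ both dynamics have
$$\Delta_1=|\Sigma|\,\min_{\nu\cdot a\ne0}\frac{\tau(\nu)}{|\nu\cdot a|}.$$
This has the same form as the cleavage energy in \cite{FS}. For large $\beta$ we also show that the width of the unit cube is $\tau_1$ and that of the torus is $2\tau_1$.

\section{Preliminaries}

Constants $c,C>0$ do not depend on $L$ and may change from line to line. Boxes have sides parallel to the axes. We write $\|f\|$ for the norm of $L^2(\pi)$.

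\subsection{Profiles and equilibrium results}

The \emph{profile} of $\sigma$ is
$$\rho_\sigma(y)=\frac{m_*+\sigma_{\lfloor Ly\rfloor}}{2m_*},\qquad y\in\Omega .$$
It belongs to $\cX=\{\rho\in L^\infty(\Omega):|\rho|\le1/m_*\}$, which is compact in the weak* topology. This topology is induced by the norm
$$\|\rho\|_\Box=\sup_{B\text{ a box}}\Big|\int_{B\cap\Omega}\rho\,\Big|,$$
the torus being identified with $[0,1)^d$. On indicator functions it coincides with the $L^1$ topology. We identify $E$ with $\chi_E$ and set $\cP=\infty$ on the rest of $\cX$. A set of profiles also stands for the set of configurations with these profiles.

We say that $\mu$ satisfies the large deviation principle (LDP) with a lower semicontinuous rate $\mathcal I$ if, for open $\cU$ and closed $\mathcal F$ in $\cX$,
$$\liminf_{L\to\infty} N^{-1}\log\mu(\cU)\ge-\inf_\cU \mathcal I,\qquad \limsup_{L\to\infty} N^{-1}\log\mu(\mathcal F)\le-\inf_{\mathcal F}\mathcal I .$$
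We rely on the following known results.

\begin{theorem}\label{th:known}
Let $d\ge3$ and $\beta>\beta_c$.
\begin{itemize}
\item[(i)] {\rm\cite{Bo06}} Every translation invariant Gibbs measure on $\Z^d$ is a convex combination of the extremal measures $\mu^+$ and $\mu^-$.
\item[(ii)] {\rm\cite[Theorem 1.1]{DGR}} There is $c>0$ with $0\le\Cov_{\mu^+}(\sigma_0,\sigma_x)\le e^{-c|x|}$ for all $x$.
\item[(iii)] {\rm\cite{CP01}} If $\Omega$ is a Lipschitz domain, then $\mu$ satisfies the LDP with rate $\cP$.
\end{itemize}
\end{theorem}

Part (iii) is the case of free boundary conditions in \cite{CP01}. There it is formulated in $L^1$ after averaging over blocks of side $o(L)$, and such averaging changes a profile by $o(1)$ in $\|\cdot\|_\Box$. The two hypotheses on the temperature made in \cite{CP01} hold for all $\beta>\beta_c$ by \cite{Bo05,Bo06}. The versions of (iii) for the torus and for fixed magnetization are derived in Section \ref{sec:ldp}.

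\subsection{Interpolation}

For $f:S\to\R$ let
$$|\nabla f|^2(\sigma)=\sum_\zeta(f(\zeta)-f(\sigma))^2,\qquad \cD(f)=\int|\nabla f|^2\,d\pi .$$
The sum is over those $\zeta\in S$ which differ from $\sigma$ at one site (Glauber) or at two arbitrary sites (Kawasaki). The form $\cD$ agrees with the Dirichlet form of the dynamics up to a factor $L^{C}$. For Glauber dynamics this is obvious. For Kawasaki dynamics it is the usual moving particle argument, cf.\ \cite{Yau}. To exchange $\sigma_x=1$ and $\sigma_y=-1$, take a self-avoiding path from $x$ to $y$. Move the last plus spin on the path to $y$, then the preceding one to the vacated site, and so on. There are at most $\#\Lambda$ moves, and each intermediate configuration differs from $\sigma$ in at most four sites. We may therefore use $\cD$ in all Rayleigh quotients.

Given $\sigma,\sigma'$ and $X\subset\Lambda$, let $(\sigma^X,\sigma'^X)$ be the pair obtained by \emph{swapping} the two configurations on $X$. If a set $U=\{x_1,\dots,x_p\}$ is enumerated and $I$ is a cyclic interval of $\Z/p\Z$, possibly empty or full, we put $X(I)=\{x_i:i\in I\}$. There are at most $(p+1)^2$ such intervals.

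\begin{lemma}\label{lem:path}
If $\sigma,\sigma'\in S$ agree outside $U$, then
$$(f(\sigma)-f(\sigma'))^2\le(p+1)^2\sum_{I:\ \sigma^{X(I)}\in S}|\nabla f|^2(\sigma^{X(I)}).$$
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality it suffices to join $\sigma$ to $\sigma'$ by a simple path of configurations $\sigma^{X(I)}\in S$ whose steps occur in $|\nabla f|^2$. For Glauber dynamics we use the initial intervals.

For Kawasaki dynamics let $\sigma\neq\sigma'$, and arrange the sites at which they differ on a circle, in the given order. The numbers $(\sigma_x-\sigma'_x)/2=\pm1$ have sum zero. They are therefore the increments of a height function on the gaps between these sites. A lowest and a highest gap split the circle into two arcs. Let $a_0,\dots,a_s$ and $b_0,\dots,b_t$ be the heights along the arcs, starting at the lowest gap. Swapping the first $i$ sites of the first arc and the first $j$ sites of the second preserves the magnetization exactly if $a_i=b_j$.

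Consider the graph of these pairs $(i,j)$, where two pairs are adjacent if both indices differ by one. The degree of $(i,j)$ is $\alpha^+\gamma^++\alpha^-\gamma^-$, where $\alpha^\pm$ and $\gamma^\pm$ count the upward and downward steps available at $i$ and at $j$. This number is even except at $(0,0)$ and $(s,t)$, where it is one. Hence these two vertices lie in the same component. Each edge changes two spins, so we obtain the required path.
\end{proof}

A \emph{front} of a lattice box is the set of edges between a lexicographic initial segment of the box and the rest of the box. It contains at most one edge of each lattice line. Let $T_U$ denote conditional expectation under $\pi$ given the spins outside $U$.

\begin{lemma}\label{lem:block}
Let $U$ be the intersection of $\Lambda$ with the union of at most two disjoint boxes with sides at most $\ell\le CL$.
\begin{itemize}
\item[(i)] We have $\|f-T_Uf\|^2\le L^Ce^{C\ell^{d-1}}\cD(f)$. In particular $\lambda_1\ge e^{-CN}$.
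\item[(ii)] The law $q$ of $\sum_{x\in U}\sigma_x$ under the free Ising measure on $U$ satisfies
$$q(m)\,q(m')\le L^Ce^{C\ell^{d-1}}q(m+t)\,q(m'-t)\qquad\text{for even }t\in[0,m'-m].$$
\end{itemize}
\end{lemma}

\begin{proof}
Enumerate $U$ box by box in lexicographic order. At most $C\ell^{d-1}$ edges join $X(I)$ to $U\setminus X(I)$. For any common boundary condition, swapping on $X(I)$ is thus a bijection of pairs which changes their weight by a factor of at most $e^{C\ell^{d-1}}$. For (i), write the conditional variance as an average of $\frac12(f(\sigma)-f(\sigma'))^2$ and apply Lemma \ref{lem:path}. For (ii), note that a pair with magnetizations $(m,m')$ acquires the magnetizations $(m+t,m'-t)$ when a suitable initial interval is swapped.
\end{proof}

\subsection{Two replicas}

Let $\sigma,\sigma'$ be independent Ising configurations on two graphs which contain a common lattice region $R$. Except in Section \ref{sec:cell} and Lemma \ref{lem:torus}, both graphs and $R$ are equal to $\Lambda$. Put $s=(\sigma+\sigma')/2$ and $u=(\sigma-\sigma')/2$ on $R$. Given the spins, declare each edge $xy$ of $R$ with $u_xu_y=1$ \emph{open} with probability $1-e^{-4\beta}$, independently. All other edges are closed. Let $\omega$ be the set of open edges and $\PP$ the law of $(\sigma,\sigma',\omega)$. Clusters are the components of $\omega$, including isolated sites.

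We have $\sigma_x\sigma_y+\sigma'_x\sigma'_y=2s_xs_y+2u_xu_y$. An edge of $R$ therefore contributes to $\PP$ the factor $e^{2\beta s_xs_y}$ times
$$e^{-2\beta|u_xu_y|}\ \text{ if it is closed},\qquad (e^{2\beta}-e^{-2\beta})\chi_{\{u_xu_y=1\}}\ \text{ if it is open}.$$
This yields two rules.
\begin{itemize}
\item[(R1)] Closing an open edge multiplies the probability of a triple by at least $e^{-4\beta}$.
\item[(R2)] Swapping on a union $X$ of clusters preserves the probability, provided that all edges of the two graphs which meet $X$ belong to $R$.
\end{itemize}
We also use that a set with at most $KN$ elements has at most $(eK/\kappa)^{\kappa N}$ subsets with at most $\kappa N$ elements, for $0<\kappa\le K$.

Given $r\in\mathbb N$, a site is \emph{long} if an open path joins it to a site at $\ell^\infty$-distance $r$. An open edge is long if both of its endpoints are long. The cluster of any other open edge has diameter less than $2r$.

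\section{Estimates on a mesoscopic cell}

\subsection{Mesoscopic localization}\label{sec:cell}

The goal of this section is the following estimate. It says that two configurations with nearly the same profile can be interpolated at a cost which is negligible on the scale $N$.

\begin{theorem}\label{th:exchange}
Let $E\subset\Omega$ be measurable, let $\cV$ be a neighborhood of $E$ in $\cX$, and let $\delta>0$. There are an open neighborhood $\cU\subset\cV$ of $E$ and $c>0$ with the following property. For large $L$ there exist an event $G\subset\{\sigma,\sigma'\in\cU\}$ and, on $G$, an enumeration of $\Lambda$ depending only on $\omega$, such that
\begin{align}
\PP(\{\sigma,\sigma'\in\cU\}\setminus G)&\le e^{-cL^d},\label{eq:ex1}\\
\PP(G,\ \sigma^{X(I)}=\zeta)&\le e^{\delta N}\mu(\cV)\,\mu(\zeta)\,\chi_\cV(\zeta)\label{eq:ex2}
\end{align}
for all cyclic intervals $I$ and all configurations $\zeta$.
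\end{theorem}

We begin with the problem on a single cell, whose side $n$ satisfies $1\ll r\ll n\ll L$.

\begin{lemma}\label{lem:cell}
For every $\varepsilon>0$ there are $r,n\in\mathbb N$ such that the following holds. Let $Q$ be a lattice cube of side $n$, and let $\sigma,\sigma'$ be independent Ising configurations in $Q$ with arbitrary, possibly different, boundary conditions. Let $Y_Q$ count the sites of $Q$ which are long or within distance $r$ of $Q^c$. Then, for either sign,
\begin{equation}\label{eq:cell}
\EE\, Y_Q\le\EE\sum_{x\in Q}\Big(1\pm\frac{\sigma_x+\sigma'_x}{2m_*}\Big)+\varepsilon n^d .
\end{equation}
\end{lemma}

\begin{proof}
First let both replicas have plus boundary conditions in a large box. The boundary terms depend only on $s$, so swapping a cluster still preserves $\PP$. Hence, for $x\ne0$,
$$\PP(0\leftrightarrow x)=\EE\, u_0u_x=\tfrac12\Cov(\sigma_0,\sigma_x).$$
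We sum over $|x|_\infty=r$ and let the box exhaust $\Z^d$. By Theorem \ref{th:known}(ii) we can fix $r$ such that the origin is long with probability at most $\varepsilon/2$ under $\mu^+\otimes\mu^+$. The same holds under $\mu^-\otimes\mu^-$. Consider the local functions
$$\varphi^\pm(\sigma,\sigma')=\PP(0\text{ is long}\mid\sigma,\sigma')-\Big(1\pm\frac{\sigma_0+\sigma'_0}{2m_*}\Big).$$
The last bracket has mean $0$ or $2$ if the two phases are equal, and mean $1$ if they are opposite. So $\varphi^\pm$ has mean at most $\varepsilon/2$ under each of the four products of $\mu^+$ and $\mu^-$.

Every translation invariant Gibbs measure of the pair is a mixture of these four products. Indeed, by Theorem \ref{th:known}(i) the spatial averages of $\sigma$ and $\sigma'$ converge almost surely to $\pm m_*$. The signs are shift invariant tail variables. Conditioning on them, we may assume that both marginals are pure. Given $\sigma'$, the law of $\sigma$ is almost surely Gibbs. These conditional laws average to an extremal measure and hence coincide with it, which proves independence.

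Suppose now that \eqref{eq:cell} fails, with a fixed sign, along a sequence $n\to\infty$. Average the law of the pair over the translations which move a site of $Q$ to the origin. A subsequential limit is a translation invariant Gibbs measure of the pair under which $\varphi^\pm$ has mean at least $\varepsilon$. This is a contradiction.
\end{proof}

Since the bound is affine, it can be summed over cells. For an open set $U\subset\Omega$ with $|\partial U|=0$ put
$$\Phi_{E,U}(\rho)=\int_{U\setminus E}\rho+\int_{U\cap E}(1-\rho).$$
This function is continuous on $\cX$ and vanishes if $\rho=\chi_E$ on $U$.

\begin{lemma}\label{lem:long}
Let $E$ be measurable, and let $R$ contain the sites and edges in $LU$. For every $\varepsilon>0$ there are $r\in\mathbb N$ and $c>0$ such that, for large $L$, with probability at least $1-e^{-cL^d}$,
$$L^{-d}\,\#\{x\in LU:x\text{ is long}\}\le\Phi_{E,U}(\rho_\sigma)+\Phi_{E,U}(\rho_{\sigma'})+\varepsilon .$$
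\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:cell} with $\varepsilon'=\varepsilon/(3|U|)$, and tile $LU$ by cells $Q$ of side $n$, up to $o(L^d)$ sites. Choose the minus sign in \eqref{eq:cell} if $LE$ fills more than half of the cell, and the plus sign otherwise. The rescaled union of the cells with the minus sign converges to $E\cap U$ in $L^1$. Hence the sums on the right of \eqref{eq:cell} add up to
$$L^d\big(\Phi_{E,U}(\rho_\sigma)+\Phi_{E,U}(\rho_{\sigma'})+o(1)\big),$$
uniformly in the spins. The difference between $Y_Q$ and the corresponding sum is bounded by $Cn^d$ and depends only on the spins and edges in $Q$. Given the spins outside $Q$ and the edges inside the other cells, its mean is at most $\varepsilon'n^d$. The claim follows from the Azuma--Hoeffding inequality.
\end{proof}

\subsection{Proof of Theorem \ref{th:exchange}}

We choose small parameters $\theta$, $\varepsilon$, $\eta$, in this order, and put $\ell=\lfloor\theta L\rfloor$ and $\cU=\{\rho:\|\rho-\chi_E\|_\Box<\eta\}$. Take $r$ from Lemma \ref{lem:long} with $U=\Omega$. Let $G$ be the event that $\sigma,\sigma'\in\cU$ and that there are at most $4\varepsilon L^d$ long sites. For small $\eta$ we have $\Phi_{E,\Omega}\le\varepsilon$ on $\cU$, and \eqref{eq:ex1} follows.

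\emph{Step 1: choice of the cuts.} For $0\le i<\ell$ let $\Gamma_i$ consist of the edges $\{x,x+\e_j\}$, $1\le j\le d$, with $x_j\equiv i\pmod\ell$. On the torus we use coordinates in $\{0,\dots,L-1\}$. These grids are disjoint, and each has at most $K(\theta)N$ edges. Each splits $\Lambda$ into blocks $B_1,\dots,B_J$, which are intersections of $\Lambda$ with boxes of sides at most $2\ell$. Here $J\le J(\theta)$.

On $G$ one of the grids contains at most $\kappa N$ long edges, where $\kappa=C\varepsilon/\theta$. Take the first such grid, and let $\omega^\circ$ arise from $\omega$ by closing these edges. Every cluster of $\omega^\circ$ either lies in one block or has diameter less than $2r$. Assign each cluster to the first block that it meets, and let $X_j$ be the union of the clusters assigned to $B_j$. Then $X_j$ lies in the box $B_j^+$ obtained by enlarging the box of $B_j$ by $2r$, and $\#(X_j\triangle B_j)=O(N)$. We enumerate $\Lambda$ by listing $X_1,\dots,X_J$ in turn, each in the lexicographic order of $B_j^+$.

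\emph{Step 2: the interpolated profiles.} Up to $O(N)$ sites, $X(I)$ is the intersection of $\Lambda$ with a union of at most $CJ$ disjoint boxes. The profiles of $\sigma^{X(I)}$ and $\sigma'^{X(I)}$ are therefore within $CJ\eta+o(1)$ of $\chi_E$. For small $\eta$ both lie in $\cV$.

\emph{Step 3: the cost.} Fix $I$, and let $D$ be the set of edges of $\omega$ between $X(I)$ and its complement. The edges of $D\setminus\omega^\circ$ form a subset of the chosen grid with at most $\kappa N$ elements. No edge of $\omega^\circ$ joins two different sets $X_j$. So the edges of $D\cap\omega^\circ$ lie in two fronts of the boxes $B_j^+$, one for each end of $I$. There are at most $L^C$ choices for the grid and the fronts. Hence
$$\#D\le(\kappa+C\theta^{d-1})N,$$
and $D$ takes at most $L^C(eK(\theta)/\kappa)^{\kappa N}2^{C\theta^{d-1}N}$ values. The map
$$(\sigma,\sigma',\omega)\longmapsto(\sigma^{X(I)},\sigma'^{X(I)},\omega\setminus D;\,D)$$
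is injective, because $\omega$ determines $X(I)$. Moreover, $X(I)$ is a union of clusters of $\omega\setminus D$. By (R1) and (R2) the probability of the old triple is at most $e^{4\beta\#D}$ times that of the new one. If first $\theta$ and then $\varepsilon$ are small enough, we conclude that
$$\PP\big(G,\ \sigma^{X(I)}=\zeta,\ \sigma'^{X(I)}=\zeta'\big)\le e^{\delta N}\mu(\zeta)\mu(\zeta').$$
By Step 2 only $\zeta,\zeta'\in\cV$ occur. Summing over $\zeta'$ gives \eqref{eq:ex2}.\qed

\subsection{Estimates on the torus and at fixed magnetization}\label{sec:ldp}

\begin{lemma}\label{lem:torus}
On the torus, $\mu$ satisfies the LDP with rate $\cP$.
\end{lemma}

\begin{proof}
As $\cX$ is compact, every subsequence has a further subsequence along which the LDP holds with some rate $\mathcal I$, see \cite[Section 4.1]{DZ}. We show that $\mathcal I=\cP$. The rate is translation invariant. Let $\mu^\Box$ be the free measure for the domain $(0,1)^d$. The laws of the profile under $\mu$ and $\mu^\Box$ agree up to a factor $e^{CN}$. So $\mathcal I$ is finite exactly on the sets of finite perimeter.

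Let $\sigma$ have law $\mu$, and let $\sigma'$ have law $\mu'$ with rate $\mathcal I'$. We consider two cases: $\mu'=\mu^\Box$ with $X=(t,1-t)^d$, and $\mu'=\mu$ with $X=\{\frac14<y_j<\frac34\}$. Let $E,E'$ be sets of finite perimeter which coincide in a collar $U$ around $\partial X$. Let $\tilde E,\tilde E'$ be obtained by exchanging their parts in $X$. We claim that
\begin{equation}\label{eq:modular}
\mathcal I(E)+\mathcal I'(E')=\mathcal I(\tilde E)+\mathcal I'(\tilde E').
\end{equation}
Take the collar thin, and let $R$ be the lattice region in $L(X\cup U)$. Fix neighborhoods $\cV,\cV'$ of $\tilde E,\tilde E'$ and $\varepsilon>0$. Suppose that $\sigma,\sigma'$ lie in small neighborhoods $\cU,\cU'$ of $E,E'$. By Lemma \ref{lem:long}, outside an event of probability $e^{-cL^d}$ there are at most $3\varepsilon L^d$ long sites in $LU$.

Let $X_i$ be the set of sites of $LX$ enlarged by $i$ layers, for $0\le i\le c'L$ with $c'=c'(U)$ small. The edge boundaries of these sets are disjoint and lie in $LU$. One of them contains at most $C\varepsilon N$ long edges. Close these edges, and swap on the union of the clusters contained in $X_i$. This union differs from $X_i$ by $O(N)$ sites, so the new pair lies in $\cV\times\cV'$. Given $i$ and the closed edges, the operation can be undone. By (R1) and (R2),
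$$\mu(\cU)\mu'(\cU')\le L\,(C/\varepsilon)^{C\varepsilon N}\mu(\cV)\mu'(\cV')+e^{-cL^d}.$$
Let $L\to\infty$, then $\varepsilon\to0$, and then shrink $\cV,\cV'$. This gives ``$\ge$'' in \eqref{eq:modular}, and the converse follows by symmetry.

Put $\mathcal R(E)=\mathcal I(E)-\cP(E)-\mathcal I(\emptyset)$. We show by induction on $j=0,\dots,d$ that $\mathcal R(E)=0$ whenever, for each $i>j$, the set $E$ avoids a neighborhood of some hyperplane $\{y_i=\text{const}\}$. For $j=0$ we translate $E$ into the open cube and use the first case of \eqref{eq:modular} with $E'=\emptyset$. For $j\ge1$ let
$$Y=\{y:\dist(y_j,0)>\tfrac1{10}\},\qquad Y'=\{y:\dist(y_j,\tfrac12)>\tfrac1{10}\}.$$
We use the second case with $E'=E\cap Y\cap Y'$. By locality, $\cP$ satisfies the same identity. Hence
$$\mathcal R(E)=\mathcal R(E\cap Y')+\mathcal R(E\cap Y)-\mathcal R(E\cap Y\cap Y')=0$$
by the induction hypothesis. Thus $\mathcal I=\cP+\mathcal I(\emptyset)$, and $\min\mathcal I=0$ gives $\mathcal I(\emptyset)=0$.
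\end{proof}

\begin{lemma}\label{lem:ldp}
For both dynamics, $\pi$ satisfies the LDP bounds with rate $\cP$ on $\cA$ and $\infty$ on $\cX\setminus\cA$.
\end{lemma}

\begin{proof}
Only the Kawasaki case remains. On $S$ we have $\int\rho_\sigma\to v$ uniformly, so the upper bound follows from that for $\mu$ and compactness.

For the lower bound let $E\in\cA$ and $\delta>0$. Let $\cV$ be a neighborhood of $E$, which we may assume so small that $\mu(\cV)\le e^{-(\cP(E)-\delta)N}$ for large $L$. Take $\cU$ and $G$ from Theorem \ref{th:exchange}. Removing or adding a small ball, we find $E_-,E_+\in\cU$ with $|E_-|<v<|E_+|$ and $\cP(E_\pm)\le\cP(E)+\delta$. By the LDP for $\mu$ and \eqref{eq:ex1},
$$\PP\Big(G,\ \sum_x\sigma_x<M_L<\sum_x\sigma'_x\Big)\ge e^{-(2\cP(E)+3\delta)N}.$$
On this event $\sigma^{X(I)}\in S$ for some initial interval $I$. By \eqref{eq:ex2} its probability is at most $L^Ce^{\delta N}\mu(\cV)\pi(\cV)$. Hence $\pi(\cV)\ge e^{-(\cP(E)+6\delta)N}$ for large $L$.
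\end{proof}

\section{Proof of the main theorem}

\subsection{Estimates in the high energy regime}

We first show that sets of very small measure cannot act as traps.

\begin{lemma}\label{lem:high}
For all $\delta,K>0$ there is $K'>0$ such that, for large $L$, every $A\subset S$ with $\pi(A)\le e^{-K'N}$ satisfies
$$\int_Af^2\,d\pi\le e^{\delta N}\cD(f)+e^{-KN}\|f\|^2\qquad\text{for all }f.$$
\end{lemma}

\begin{proof}
Partition $\Lambda$ into a bounded number of blocks $B_1,\dots,B_J$ with sides at most $\theta L$. By Lemma \ref{lem:block}(i) we can fix $\theta$ such that
\begin{equation}\label{eq:blockgap}
\|f-T_Uf\|^2\le e^{\delta N/2}\cD(f)
\end{equation}
whenever $U$ is a union of at most two blocks. The operators $T_U$ are contractions. So $T=T_{B_1}\cdots T_{B_J}$ satisfies $\|f-Tf\|\le\sum_j\|f-T_{B_j}f\|$, and for every $A'\subset A$,
\begin{equation}\label{eq:split}
\int_{A'}f^2\,d\pi\le2J^2e^{\delta N/2}\cD(f)+2\pi(A)\sup_{A'}|Tf|^2 .
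\end{equation}
The kernel $T$ resamples each block once, and only $O(N)$ edges join different blocks. For Glauber dynamics this gives $T(\sigma,\zeta)\le e^{CN}\pi(\zeta)$. Hence $|Tf|\le e^{CN}\|f\|$, and \eqref{eq:split} with $A'=A$ proves the claim.

For Kawasaki dynamics $T$ preserves the vector $m(\sigma)=(m_1,\dots,m_J)$ of block magnetizations. Let $q_j$ be the law of $m_j$ under the free measure on $B_j$, and put $q(m)=\prod_jq_j(m_j)$. The same comparison now yields
\begin{equation}\label{eq:ultra}
|Tf(\sigma)|\le e^{CN}\|f\|/q(m(\sigma)).
\end{equation}
For $i\neq j$ let $A_{ij}$ be the set of $\sigma\in S$ such that $m=m(\sigma)$ satisfies
$$q(m+t(\e_i-\e_j))>e^{(K+C_1)N}q(m)\quad\text{for some }t.$$
Given the spins outside $U=B_i\cup B_j$, the law of $(m_i,m_j)$ is proportional to $q_i(m_i)q_j(m_j)$ up to a factor $e^{CN}$, with $m_i+m_j$ fixed. If $C_1$ is large, it follows that $T_U\chi_{A_{ij}}\le e^{-(K+1)N}$. By \eqref{eq:blockgap},
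\begin{equation}\label{eq:unstable}
\int_{A_{ij}}f^2\,d\pi\le2e^{\delta N/2}\cD(f)+2e^{-(K+1)N}\|f\|^2 .
\end{equation}

Suppose that $\sigma$ lies in none of the sets $A_{ij}$, and put $m=m(\sigma)$. Let $m'\ne m$ have the same sum and satisfy $q(m')>0$. Choose $i,j$ with $m_i<m'_i$ and $m_j>m'_j$, and let
$$z=\min\{m'_i-m_i,\ m_j-m'_j\}\,(\e_i-\e_j).$$
By Lemma \ref{lem:block}(ii),
$$q(m)q(m')\le e^{CN}q(m+z)\,q(m'-z)\le e^{(C+K+C_1)N}q(m)\,q(m'-z).$$
The vector $m'-z$ agrees with $m$ in more coordinates than $m'$ does. After at most $J$ such steps we obtain $q(m)\ge e^{-J(C+K+C_1)N}q(m')$. Lemma \ref{lem:ldp} gives $\pi(S)\ge e^{-CN}$, so the maximum of $q$ over the vectors with sum $M_L$ is at least $e^{-CN}$. Hence $q(m)\ge e^{-C_2N}$, with $C_2$ depending on $\delta$ and $K$.

We insert this into \eqref{eq:ultra}, use \eqref{eq:split} with $A'=A\setminus\bigcup A_{ij}$, and add \eqref{eq:unstable} over all pairs. The claim follows for large $K'$.
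\end{proof}

\subsection{Estimates near a given interface}

We write $f_\cU$ for the mean of $f$ over $\cU$ with respect to $\pi$.

\begin{lemma}\label{lem:local}
Let $\delta>0$. Every $E\in\cA$ has an open neighborhood $\cU=\cU(E)$ such that, for every $K>0$ and large $L$, we have $\pi(\cU)\le e^{-(\cP(E)-\delta)N}$ and
\begin{equation}\label{eq:local}
\int_\cU(f-f_\cU)^2\,d\pi\le e^{4\delta N}\cD(f)+e^{-KN}\|f\|^2\qquad\text{for all }f.
\end{equation}
\end{lemma}

\begin{proof}
Choose a neighborhood $\cV$ with $\mu(\cV)\le e^{-(\cP(E)-\delta)N}$, and take $\cU$ and $G$ from Theorem \ref{th:exchange}. By Lemma \ref{lem:ldp}, $\pi(\cU)\ge e^{-(\cP(E)+\delta)N}$. The left side of \eqref{eq:local} equals
$$\frac1{2\pi(\cU)}\,\EE\big[(f(\sigma)-f(\sigma'))^2;\ \sigma,\sigma'\in\cU\cap S\big].$$
By Lemma \ref{lem:path} and \eqref{eq:ex2}, the contribution of $G$ is at most
$$L^Ce^{\delta N}\frac{\mu(\cV)}{\pi(\cU)}\cD(f)\le L^Ce^{3\delta N}\cD(f).$$
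On the remaining event $B=\{\sigma,\sigma'\in\cU\cap S\}\setminus G$ we bound the square by $2f(\sigma)^2+2f(\sigma')^2$. The first term contributes $\int gf^2\,d\pi$, where
$$g(\zeta)=\PP(B\mid\sigma=\zeta)/\pi(\cU)\le1 .$$
By \eqref{eq:ex1} and Markov's inequality, the set $A=\{g>e^{-(K+1)N}\}$ satisfies $\pi(A)\le e^{-cL^d/2}$. Lemma \ref{lem:high}, with $K+1$ in place of $K$, gives
$$\int gf^2\,d\pi\le e^{\delta N}\cD(f)+2e^{-(K+1)N}\|f\|^2 .$$
The second term is treated in the same way.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Upper bound for $\lambda_k$.} If $\Delta_k=0$, it suffices to note that $\lambda_k\le L^C$. Otherwise let $0<a<\Delta_k$, and choose $E_0,\dots,E_k$ for which the minimum in \eqref{eq:Delta} exceeds $a$. Put $h_i=\cP(E_i)+a$, and let $\mathcal C_i$ be the component of $E_i$ in $\cA_{h_i}$. These compact sets are disjoint, since otherwise $H(E_i,E_j)\le\max\{h_i,h_j\}$ for some $i\ne j$.

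In a compact metric space a component is the intersection of the open and closed sets containing it. Hence there are disjoint compact sets $\mathcal K_i\supset\mathcal C_i$ such that $\mathcal K_i$ is a relatively open subset of $\cA_{h_i}$. For small $\eta$ the open sets $\cU_i=\{\rho:\dist(\rho,\mathcal K_i)<\eta\}$ are disjoint, and the closed sets
$$\mathcal F_i=\{\rho:\eta/2\le\dist(\rho,\mathcal K_i)\le2\eta\}$$
do not meet $\cA_{h_i}$. Changing two spins moves the profile by $o(1)$. So Lemma \ref{lem:ldp} gives
$$\cD(\chi_{\cU_i})\le L^C\pi(\mathcal F_i)\le e^{-(h_i-o(1))N}\le e^{-(a-o(1))N}\pi(\cU_i).$$
The $k+1$ functions $\chi_{\cU_i}$ are orthogonal. The min-max principle yields $\lambda_k\le e^{-(a-o(1))N}$. As $\lambda_1\ge e^{-CN}$, this also shows that $\Delta_k<\infty$.

\emph{Lower bound for $\lambda_k$.} Fix $\delta>0$, and take $K'$ from Lemma \ref{lem:high} with $K=1$. Cover $\cA_{K'+1}$ by finitely many of the neighborhoods $\cU(E)$ of Lemma \ref{lem:local}, and call the corresponding sets $E$ \emph{centers}. By Lemma \ref{lem:ldp} the uncovered set $A$ has $\pi(A)\le e^{-K'N}$. Hence
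\begin{equation}\label{eq:rest}
\int_Af^2\,d\pi\le e^{\delta N}\cD(f)+e^{-N}\|f\|^2 .
\end{equation}

Go through the centers in order of increasing energy. Mark a center $E$ if $H(E,F)>\cP(E)+\Delta_k$ for all previously marked $F$. By \eqref{eq:Delta} at most $k$ centers are marked. For every center $E$ there is a marked center $F$, possibly $E$ itself, in the same component $\mathcal C$ of $\cA_{\cP(E)+\Delta_k+\delta}$. Since $\mathcal C$ is connected, there is a finite chain
$$\cU(E)=\cU_0,\ \cU_1,\ \dots,\ \cU_p=\cU(F)$$
of neighborhoods from Lemma \ref{lem:local} in which consecutive members share a point of $\mathcal C$. None of these choices depends on $L$. By Lemma \ref{lem:ldp}, for large $L$,
$$\pi(\cU_i\cap\cU_{i+1})\ge e^{-(\cP(E)+\Delta_k+2\delta)N}.$$

Suppose that $f_{\cU(F)}=0$ for all marked $F$. Let $Q(f)$ be the right side of \eqref{eq:local} with $K=\Delta_k+3\delta+1$. Then
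$$(f_{\cU_i}-f_{\cU_{i+1}})^2\,\pi(\cU_i\cap\cU_{i+1})\le4Q(f).$$
Summing along the chain and using $\pi(\cU_0)\le e^{-(\cP(E)-\delta)N}$, we get
$$\int_{\cU_0}f^2\,d\pi\le Q(f)+\pi(\cU_0)f_{\cU_0}^2\le Ce^{(\Delta_k+3\delta)N}Q(f).$$
We sum over the centers and add \eqref{eq:rest}. This gives
$$\|f\|^2\le Ce^{(\Delta_k+7\delta)N}\cD(f)+Ce^{-N}\|f\|^2$$
on a subspace of codimension at most $k$. The last term can be absorbed. The min-max principle yields $\lambda_k\ge e^{-(\Delta_k+8\delta)N}$ for large $L$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:width}]
Let $(E_t)$ be a path from $\emptyset$ to $\Omega$. For any $E\in\cA$ the sets $E\cap E_t$ join $\emptyset$ to $E$, with energy at most $\cP(E)+\cP(E_t)$. Hence $H(E,F)\le\max\{\cP(E),\cP(F)\}+W(\Omega)$, that is, $\Delta_1\le W(\Omega)$.

Since $\Delta_1\ge H(\emptyset,\Omega)$, it remains to show $W(\Omega)\le H(\emptyset,\Omega)$. Let $h>H(\emptyset,\Omega)$ and $\eta>0$. Then $\emptyset$ and $\Omega$ are joined by a finite sequence in $\cA_h$ in which consecutive sets $E,F$ satisfy $|E\triangle F|<\eta$. For such a pair choose a grid of cubes of side $\theta$ whose faces carry no perimeter of $E$ or $F$ and meet $E\triangle F$ in area at most $C\eta/\theta$. Replace $E$ by $F$ cube by cube, beginning with the cubes in which this lowers the energy. In each cube first remove $E$ and then insert $F$, by sweeping with a hyperplane. This continuous path has energy at most $h+C(\eta/\theta+\theta^{d-1})$. Let $\eta\to0$ and then $\theta\to0$.
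\end{proof}

\section{Examples: bars, cubes and tori}\label{sec:ex}

Let $a$ be a unit vector and $\Sigma\subset a^\perp$ a bounded connected Lipschitz domain of area $|\Sigma|$. We consider the cylinder
$$\Omega=\{ta+y:0<t<l,\ y\in\Sigma\}.$$
We also allow the torus, with $a=\e_1$ and $\Sigma=(\R/\Z)^{d-1}$. A \emph{segment} is the part of $\Omega$ in which $t$ ranges over an interval. Put
$$\gamma_a=\min_{\nu\cdot a\ne0}\frac{\tau(\nu)}{|\nu\cdot a|},\qquad b=\gamma_a|\Sigma|.$$
By \eqref{eq:tau} we have $\gamma_{\e_1}=\tau_1$. Since $\tau(\nu)\ge\gamma_a|\nu\cdot a|$, slicing shows that the energy of $E$ in an open set is at least $\gamma_a$ times the integral over $y\in\Sigma$ of the number of jumps of $\chi_E$ on $y+\R a$ in that set.

\begin{lemma}\label{lem:cut}
For $h>0$ there is $\varepsilon_0=\varepsilon_0(\Sigma,h,d)>0$ with the following property. If $Z,Z'$ are disjoint segments of length $h$ with $|Z\cap E|\le\varepsilon_0$ and $|Z'\setminus E|\le\varepsilon_0$, then $\cP(E)\ge b$. On the torus, $\cP(E)\ge2b$.
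\end{lemma}

\begin{proof}
For $h/4\le t\le h/2$ let $Z_t$ be the segment of length $2t$ concentric with $Z$, and let $V(t)=|E\cap Z_t|$. For a.e.\ $t$, $V'(t)$ is the area of $E$ on the two ends of $Z_t$. Suppose that $V(h/4)>0$. Since $\int(V^{1/d})'\,dt\le\varepsilon_0^{1/d}$, on a set of $t$ of positive measure
$$V'(t)\le4dh^{-1}\varepsilon_0^{1/d}\,V(t)^{(d-1)/d}.$$
The relative isoperimetric inequality in $Z$ gives $cV(t)^{(d-1)/d}\le\Per(E;Z_t)+V'(t)$. For small $\varepsilon_0$ we obtain $\Per(E;Z_t)\ge d\,V'(t)$, and then $\cP(E\setminus Z_t)\le\cP(E)$ by \eqref{eq:tau}.

We may therefore assume that a subsegment of $Z$ is empty. In the same way we may assume that a subsegment of $Z'$ is full. Then almost every line parallel to $a$ carries a jump, and on the torus it carries two.
\end{proof}

\subsection{Long bars}

\begin{theorem}
There is $v_0=v_0(\Sigma,d)$ such that the cylinder has $\Delta_1=\gamma_a|\Sigma|$ for all $\beta>\beta_c$. This holds for Glauber dynamics if $|\Omega|\ge2v_0$, and for Kawasaki dynamics if $\min\{v,|\Omega|-v\}\ge2v_0$.
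\end{theorem}

\begin{proof}
We first find $v_0$, independent of $l$, such that
\begin{equation}\label{eq:bar}
\min\{|E|,|\Omega\setminus E|\}\ge v_0\quad\Longrightarrow\quad\cP(E)\ge b .
\end{equation}
Suppose that $\cP(E)<b$, so that $\Per(E;\Omega)\le d|\Sigma|$. Split $\Omega$ into segments $Z_j$ with lengths in $[1,2]$. By the relative isoperimetric inequality,
$$\sum_j\min\{|Z_j\cap E|,|Z_j\setminus E|\}\le C(\Sigma,d).$$
Take $\varepsilon_0<|\Sigma|/2$ from Lemma \ref{lem:cut} with $h=1$. If $|Z_j\cap E|>\varepsilon_0$ for all $j$, then $|\Omega\setminus E|\le2|\Sigma|C/\varepsilon_0$. This is excluded for large $v_0$. The same argument applies to the complement. So Lemma \ref{lem:cut} applies and proves \eqref{eq:bar}.

Let $\nu$ be an optimal unit normal with $\nu\cdot a>0$. The sets $\Omega\cap\{y\cdot\nu<s\}$ have energy at most $b$, and every path from $\emptyset$ to $\Omega$ contains a set of volume $|\Omega|/2$. Thus $W(\Omega)=b$, which settles Glauber dynamics.

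For Kawasaki dynamics let $E_-=\Omega\cap\{y\cdot\nu<s_-\}$ and $E_+=\Omega\cap\{y\cdot\nu>s_+\}$ have volume $v$. By \eqref{eq:bar} both have the minimal energy $b$. They are joined by slabs of volume $v$, so $H(E_-,E_+)\le2b$. Conversely, the first half of the cylinder contains at least half of $E_-$ and at most half of $E_+$. Any connected subset of $\cA$ containing $E_\pm$ therefore contains a set with volume $v/2$ in each half. Applying \eqref{eq:bar} in both halves, we get $H(E_-,E_+)=2b$. Hence $\Delta_1\ge b$.

Now let $E\in\cA$ be arbitrary, and let $\alpha_0,\alpha_l$ be the areas of its traces on the two ends of $\Omega$. Assume first that $\alpha_l\le\alpha_0$. For $s\le s_-\le t$ put
$$E_{s,t}=\Omega\cap\big(E\cup\{y\cdot\nu<s\}\big)\cap\{y\cdot\nu<t\}.$$
Let the added and the removed volume both equal $w$, and let $w$ increase from $0$ to $|E_-\setminus E|$. This defines a continuous path in $\cA$ from $E$ to $E_-$.

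If a line parallel to $a$ meets $\{y\cdot\nu=s\}$ in $\Omega\setminus E$, then it either starts outside $E$ or carries a jump in $\{y\cdot\nu<s\}$. For a.e.\ $s$ the new interface on this plane therefore costs at most $\gamma_a(|\Sigma|-\alpha_0)$ more than the interface removed in $\{y\cdot\nu<s\}$. Likewise, the net cost at $t$ is at most $\gamma_a\alpha_l$. By lower semicontinuity, for all $s,t$,
$$\cP(E_{s,t})\le\cP(E)+\gamma_a(|\Sigma|-\alpha_0+\alpha_l)\le\cP(E)+b .$$
If $\alpha_l>\alpha_0$, the same construction leads to $E_+$. Since $H(E_-,E_+)=2b\le\cP(E)+b$, in both cases $H(E,E_-)\le\cP(E)+b$. Hence $\Delta_1\le b$.
\end{proof}

\subsection{Cubes and tori}

\begin{theorem}
There is $\beta_0(d)$ such that for $\beta\ge\beta_0$ the relaxation time of Glauber dynamics is $\exp((\tau_1+o(1))L^{d-1})$ in the cube $\{0,\dots,L\}^d$ with free boundary conditions, and $\exp((2\tau_1+o(1))L^{d-1})$ on the torus $(\Z/L\Z)^d$.
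\end{theorem}

\begin{proof}
Let $p=1$ for the cube and $p=2$ for the torus. The slabs $\{0<y_1<t\}$ show that $W(\Omega)\le p\tau_1$. It suffices to prove that, for large $\beta$, every set of volume $\frac12$ has energy at least $p\tau_1$.

Suppose that this fails for sets $E_j$ and $\beta_j\to\infty$. The Peierls bounds $(2\beta-C)|\nu|_1\le\tau(\nu)\le2\beta|\nu|_1$, with $C=C(d)$, show that $\tau/\tau_1\to|\cdot|_1$ uniformly on the sphere. A subsequence of $\chi_{E_j}$ therefore converges in $L^1$ to some $g=\chi_E$ with $|E|=\frac12$ and $\sum_i|D_ig|(\Omega)\le p$.

Let $\Var_i$ denote the variance along lines in direction $\e_i$. It is at most $\frac14$, and it vanishes unless the line carries at least $p$ jumps. By the Efron--Stein inequality,
$$\frac14=\Var g\le\sum_i\int\Var_ig\le\frac1{4p}\sum_i|D_ig|(\Omega)\le\frac14 .$$
Equality in the first inequality forces $g$ to be a sum of functions of one variable. As $g$ takes only two values, it depends on a single coordinate, say $y_1$. Thus $E$ is a slab. The constant $\varepsilon_0$ in Lemma \ref{lem:cut} does not depend on $\beta$, so the lemma applies to $E_j$ for large $j$. It gives $\cP(E_j)\ge p\tau_1$, a contradiction.
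\end{proof}

\end{document}
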